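\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ti}{\tilde}
\newcommand{\eps}{\epsilon}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\ord}{\operatorname{ord}}
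\newcommand{\init}{\operatorname{in}}

\begin{document}

\title{Formal groups and non-displaceable toric moment fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a moment fiber of a toric orbifold is non-displaceable if
the critical point equation of the Hori-Vafa potential has a solution
in some formal group over some valued field. The additive group over
the Novikov field gives back the non-displaceability theorems of
Woodward \cite{wo} and Fukaya-Oh-Ohta-Ono \cite{fooo2}. Other choices
detect new fibers, already on a Fano threefold, and show that a fiber
which is not bulk-balanced need not be displaceable. As an application
we determine the displaceable fibers of every toric Fano threefold, for
every toric symplectic form. The proof is a Borsuk-Ulam argument and
uses no holomorphic curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

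A compact Lagrangian in a symplectic manifold is {\em displaceable} if
some Hamiltonian isotopy moves it off itself. For the torus orbits of a
toric manifold one hopes to read this property from the moment
polytope. Obstructions were found by Cho-Oh \cite{chooh},
Entov-Polterovich \cite{ep} and Fukaya-Oh-Ohta-Ono \cite{fooo1},
\cite{fooo2}. Woodward \cite{wo} obtained the Floer-theoretic
obstructions by counting disks in a vector space of which the toric
variety is a quotient, and extended them to orbifolds; see
Wilson-Woodward \cite{ww} and Cho-Poddar \cite{cp} for further results
in that case. Displacing isotopies come from the probes of McDuff
\cite{mc} and the extended probes of Abreu-Borman-McDuff \cite{abm}.

On a compact toric manifold, the fibers detected by Floer cohomology
with bulk deformations are called {\em bulk-balanced} \cite{fooo2}.
The methods of \cite{wo}, \cite{ww} detect no others \cite{abm}. Fukaya
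et al asked whether all the remaining fibers are displaceable. The
question is restated by Kim-Lee \cite{kl}, and a positive answer is
expected in \cite[Section 1.1]{abm}. We show that the answer is
negative in every dimension $2n \ge 6$, by strengthening the criterion
of \cite{wo}.

We work in the setting of that paper. Let $X = \C^N$, let $G \subset
U(1)^N$ be a subtorus, and let $X \qu G$ be a locally free symplectic
quotient, with its action of the $n$-torus $T = U(1)^N/G$. The standard
basis of $\Z^N$ projects to generators $v_1,\ldots,v_N$ of the integral
lattice $\ft_\Z$ of $T$. The moment polytope consists of the $\lambda
\in \ft^\vee$ at which the functions
$$ l_i(\lambda) = \lan \lambda, v_i \ran - c_i, \quad i = 1,\ldots,N $$
are non-negative; some of these inequalities may be redundant. We
normalize so that the fiber $L_\lambda$ over an interior point is the
quotient by $G$ of the torus $\{ \pi |z_i|^2 = l_i(\lambda) \}$. By
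\cite[Theorems 1.1 and 7.1]{wo}, $L_\lambda$ is non-displaceable if one
of the bulk-deformed Hori-Vafa potentials
$$ W_{\lambda,\alpha}(\beta) = \sum_{i=1}^N
   e^{\alpha_i + \lan \beta, v_i \ran} q^{l_i(\lambda)} $$
has a critical point. Here $\alpha,\beta$ have coefficients in the
valuation ring of the complex Novikov field $\Lambda$. Write $x_i$ for
the $i$-th summand. Then $x_i$ has valuation $l_i(\lambda)$, and the
critical point equation is $\sum x_i v_i = 0$. This equation uses only
the addition in $\Lambda$, and we allow any other group law.

By a {\em valued field} we mean a field $K$, of any characteristic,
complete for a valuation $\nu: K \to \R \cup \{\infty\}$. We stress that
$\nu$ may be positive on a prime number. Let $\cO$ be the valuation ring
and $\m$ its maximal ideal. A one-dimensional commutative formal group
law $F(x,y) \in \cO[[x,y]]$ makes $\m$ into an abelian group, in which
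we write $+_F$ for the sum and $[k]x$ for the $k$-th multiple of $x$.

\begin{definition}
An interior point $\lambda$ is {\em $F$-balanced} if there are
$x_1,\ldots,x_N \in \m$ with $\nu(x_i) = l_i(\lambda)$ such that
\begin{equation} \label{balance}
 [\lan m, v_1 \ran] x_1 +_F \cdots +_F [\lan m, v_N \ran] x_N = 0
 \quad \text{for all } m \in \ft_\Z^\vee .
\end{equation}
\end{definition}

\begin{theorem} \label{main}
If $\lambda$ is $F$-balanced for some formal group law $F$ over some
valued field, then $L_\lambda \subset X \qu G$ is non-displaceable.
Moreover it is stably non-displaceable: $L_\lambda \times (S^1)^r$ is
non-displaceable in $X \qu G \times T^*(S^1)^r$ for every $r$.
\end{theorem}

\noindent The criterion of \cite{wo} is the case $K = \Lambda$, $F = x +
y$. The next example shows that changing $K$ already gives more.

\begin{example} \label{first}
Let $X \qu G$ be the Fano threefold $\P(\cO \oplus \cO(2)) \to \P^2$,
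with
$$ l_1 = \lambda_1, \quad l_2 = \lambda_2, \quad
   l_3 = 1 - \lambda_1 - \lambda_2 + 2\lambda_3, \quad
   l_4 = \lambda_3, \quad l_5 = 7 - \lambda_3 .$$
For the additive law, \eqref{balance} reads $x_1 = x_2 = x_3$ and $2x_1
= x_5 - x_4$. So $\lambda$ must lie on the line where $l_1,l_2,l_3$ have
a common value $t$, and the least of
$$ t + \nu(2), \quad l_4 = (3t-1)/2, \quad l_5 = (15-3t)/2 $$
must occur twice. Over $\Lambda$ we have $\nu(2) = 0$, which gives the
two bulk-balanced fibers $t = 1$ and $t = 3$. A Novikov field of
characteristic two gives $t = 8/3$. But over an extension of the $2$-adic
numbers we may take $\nu(2)$ to be any positive number. Hence {\em all
fibers with $1 \le t \le 3$ are non-displaceable}. The other fibers are
displaceable by probes, see Proposition \ref{bundles}.
\end{example}

For manifolds of dimension at most six the hypothesis of Theorem
\ref{main} can be made combinatorial. Whenever we speak of a compact
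toric manifold we use Delzant's presentation, in which the $l_i$
correspond bijectively to the facets. Say that $m \in \ft_\Z^\vee$ is an
{\em escape vector of multiplicity $d \ge 1$} at $\lambda$ if, for some
index $i$,
$$ \lan m, v_i \ran = d, \qquad \lan m, v_j \ran = 0 \ \text{ for all }
   j \neq i \text{ with } l_j(\lambda) \le l_i(\lambda) .$$
By Kim-Lee \cite[Theorems A and B]{kl}, the bulk-balanced fibers are
those with no escape vector of any multiplicity. On the other hand,
McDuff \cite[Lemma 2.4]{mc} shows that $L_\lambda$ is displaceable if
there is a {\em probe} at $\lambda$, that is, an $m \in \ft^\vee_\Z$ and
an index $i$ with
\begin{equation} \label{probe}
 \lan m, v_i \ran = 1, \qquad |\lan m, v_j \ran| \, l_i(\lambda) <
 l_j(\lambda) \ \text{ for all } j \neq i .
\end{equation}
A probe is an escape vector of multiplicity one. We show that escape
vectors of higher multiplicity can be ignored.

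\begin{theorem} \label{six}
Let $X \qu G$ be a compact toric manifold of real dimension at most
six. Then $\lambda$ is $F$-balanced for some $F$ if and only if there is
no escape vector of multiplicity one at $\lambda$. In that case
$L_\lambda$ is stably non-displaceable.
\end{theorem}

\begin{theorem} \label{fano}
Let $X \qu G$ be a smooth toric Fano threefold with any toric symplectic
form. The following are equivalent: (i) $L_\lambda$ is displaceable,
(ii) $L_\lambda$ is stably displaceable, (iii) there is an escape vector
of multiplicity one at $\lambda$, (iv) there is a probe at $\lambda$.
\end{theorem}

\noindent For the monotone symplectic form, the displaceable fibers were
determined by McDuff \cite[Theorem 1.1]{mc}.

The new fibers are common. Every compact toric manifold of dimension at
least six acquires a segment of them after two small blow-ups (Example
\ref{blowups}). In higher dimensions non-additive laws are needed as
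well: for each prime $p$ and each $h \ge 1$ there is a fiber of a Fano
toric manifold which is $F$-balanced for some $F$, but only for laws
whose reduction has characteristic $p$ and height $h$ (Proposition
\ref{heights}).

The proof of Theorem \ref{main} has three steps. In Section \ref{maps} a
displacing Hamiltonian is converted into a nowhere vanishing
$G$-equivariant map on an explicit union of products of spheres. In
Section \ref{euler} the vanishing of the corresponding Euler class gives
a relation in a ring of power series. In Section \ref{proofmain} we
evaluate this relation at a solution of \eqref{balance} and reach a
contradiction. The remaining sections contain the applications.

Several of the ideas have earlier sources. Working equivariantly on $X$
with finite-dimensional models of the action functional is the method of
Givental's fixed point theorem for toric manifolds \cite{gi}. The
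deformation argument in Section \ref{maps} is a version of the usual
proof of the energy-capacity inequality \cite{vi}, \cite{hz}. The kernel
studied in Section \ref{euler} is an ideal-valued index in the sense of
Fadell-Husseini \cite{fh}, and the Artin-Rees lemma is used there much
as in Atiyah-Segal \cite{as}. Varying the valuation on $\Z$ in tropical
geometry goes back to Bieri-Groves \cite{bg}. In Floer theory, torsion
coefficients were used for non-displaceability by Alston-Amorim
\cite{aa} and Tonkonog-Vianna \cite{tv}; see Rabah \cite{ra} for recent
foundations over $\Z$. The closest precedent for Example \ref{first}
known to us is the computation by Albers-Kang \cite{ak} of integral
Rabinowitz Floer homology for circle bundles in $\cO(-k)$, in which
$k$-adic numbers appear. That computation concerns hypersurfaces rather
than tori. Generalized cohomology theories were applied to the Arnold
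conjecture by Abouzaid-Blumberg \cite{ab}.

\section{Displacement and equivariant maps} \label{maps}

In this section and the next we forget the quotient. Let $G \subset
U(1)^N$ be any subtorus, and let
$$ \mu: X \to \R^N, \quad z \mapsto (\pi |z_1|^2,\ldots,\pi|z_N|^2) .$$
Fix $l \in \R_{>0}^N$ and put $\ti{L} = \mu^{-1}(l)$ and $|l| = \sum
l_i$. We say that $\ti{L}$ is {\em $G$-displaceable} if it is displaced
by the time-one map of some $H \in C_c^\infty([0,1] \times X)^G$.

\subsection{Spaces of polynomials}

For $c \in \R$ let $Y_c$ be the space of $N$-tuples of complex
polynomials $f_i(w) = \sum_{j \ge 0} f_{ij} w^j$ such that
$$ \pi \sum_j |f_{ij}|^2 = l_i \ \text{ for each } i, \qquad
   \sum_i l_i \deg f_i \le c .$$
This is a finite union of products of odd-dimensional spheres, empty if
$c < 0$. The torus $U(1)^N$ acts freely on it by rescaling the $f_i$.
The aim of this section is the following.

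\begin{theorem} \label{mapthm}
If $\ti{L}$ is $G$-displaceable, then for every $b \ge 0$ there are an
integer $k \ge 1$ and a continuous $G$-equivariant map
$Y_{k|l| + b} \to X^{\oplus k} \setminus \{ 0 \}$.
\end{theorem}

\subsection{The action functional}

Fix $b$, and let $H$ be a displacing Hamiltonian with time-one map
$\phi$. After reparametrizing time we may assume that $H_t = 0$ for $t$
near $0$ and $1$. We take the Hamiltonian vector field to be $\ii \nabla
H_t$. Since $\mu$ is proper, $l$ has a compact neighborhood $U$ with
\begin{equation} \label{disj}
 \phi(\mu^{-1}(U)) \cap \mu^{-1}(U) = \emptyset .
\end{equation}
Choose $\chi \in C^\infty(\R^N)$ supported in $U$ with
\begin{equation} \label{tall} \chi(l) > b + 2 \max |H| . \end{equation}
For $0 < \delta < 1/2$ let $H^\delta_t = \delta^{-1} H_{t/\delta}$ for
$t \in [0,\delta]$ and $H^\delta_t = 0$ for $t \in [\delta,1]$. For a
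smooth loop $\gamma(t) = \sum_{j \in \Z} \gamma_j e^{2\pi \ii j t}$ in
$X$ set
$$ a(\gamma) = \pi \sum_j j |\gamma_j|^2, \qquad
   \bar\mu(\gamma) = \int_0^1 \mu(\gamma(t)) \, dt ,$$
and for $s \in [0,1]$ define the $G$-invariant functional
$$ \cA_s(\gamma) = a(\gamma) - \int_0^1 H^\delta_t(\gamma(t)) \, dt
   - s \, \chi(\bar\mu(\gamma)) .$$
Its $L^2$-gradient vanishes when
\begin{equation} \label{crit}
 \dot\gamma = \ii \nabla H_t^\delta(\gamma) + 2\pi \ii s \, \eta \gamma,
 \qquad \eta = d\chi(\bar\mu(\gamma)),
\end{equation}
where $\eta \in \R^N$ acts as a diagonal matrix. Note that $\eta$ is
bounded independently of $\delta$ and $\gamma$.

\begin{lemma} \label{nocrit}
For $\delta$ sufficiently small, there is no $s \in [0,1]$ for which
\eqref{crit} has a solution with $\bar\mu(\gamma) \in U$.
\end{lemma}

\begin{proof}
Suppose there are such solutions for a sequence $\delta \to 0$. On
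$[\delta,1]$ the loop moves by a rotation, so $\mu(\gamma(t))$ has the
constant value $\mu^* = \mu(\gamma(\delta)) = \mu(\gamma(0))$ there.
Since $(1-\delta)\mu^* \le \bar\mu(\gamma)$ in each coordinate,
$\gamma(0)$ is bounded. The path $\zeta(t) = \gamma(\delta t)$, $t \in
[0,1]$, satisfies
$$ \dot\zeta = \ii \nabla H_t(\zeta) + 2 \pi \ii \delta s \, \eta \zeta .$$
So it is bounded in $C^1$, and a subsequence converges to a trajectory
of $H$ from some $z$ to $\phi(z)$. The loops are uniformly bounded, so
$\bar\mu(\gamma) - \mu^* \to 0$. Hence $\mu(z) = \mu(\phi(z)) = \lim
\mu^* \in U$, contrary to \eqref{disj}.
\end{proof}

Fix such a $\delta$. Let $W_{k,k'}$ be the finite-dimensional space of
loops with $\gamma_j = 0$ unless $-k \le j \le k'$, with the $L^2$
metric.

\begin{lemma} \label{galerkin}
There is $k_0 \ge 1$ such that for $k,k' \ge k_0$ and $s \in [0,1]$, the
restriction of $\cA_s$ to $W_{k,k'}$ has no critical point in
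$\bar\mu^{-1}(U)$.
\end{lemma}

\begin{proof}
A critical point of the restriction satisfies \eqref{crit} with $\nabla
H^\delta_t(\gamma)$ replaced by its orthogonal projection to $W_{k,k'}$.
Suppose there is a sequence of these in $\bar\mu^{-1}(U)$ with $k,k' \to
\infty$. The condition $\bar\mu(\gamma) \in U$ bounds $\gamma$ in $L^2$.
Since $\nabla H^\delta$ is bounded, the equation bounds $\dot\gamma$ in
$L^2$. So along a subsequence $\gamma$ converges uniformly and $s$
converges. The projections converge strongly to the identity of $L^2$.
Therefore the limit solves \eqref{crit} and has $\bar\mu \in U$,
contrary to Lemma \ref{nocrit}.
\end{proof}

\subsection{Construction of the map}

\begin{proof}[Proof of Theorem \ref{mapthm}]
Put $k = k_0$ and $c = k|l| + b$. Choose $k' \ge \max(k_0, c/\min l_i)$
and let $W = W_{k,k'}$. The set $W \cap \bar\mu^{-1}(U)$ is compact. So
by Lemma \ref{galerkin} the formula
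$$ Z_s = (\chi \circ \bar\mu) \,
   \frac{\nabla (\cA_s|_W)}{|\nabla (\cA_s|_W)|^2} ,$$
extended by zero, defines a smooth, compactly supported, $G$-invariant
time-dependent vector field on $W$. Its flow $\psi_s$ satisfies
$$ \frac{d}{ds} \cA_s(\psi_s(\gamma)) = - \chi(\bar\mu(\psi_s \gamma))
   + \chi(\bar\mu(\psi_s \gamma)) = 0 .$$
Thus $\psi = \psi_1^{-1}$ is an equivariant diffeomorphism of $W$ with
$\cA_0 \circ \psi = \cA_1$.

To $f \in Y_c$ associate the loop $\gamma_f(t) = e^{-2\pi \ii k t}
f(e^{2\pi \ii t})$ in $W$. It has $\bar\mu(\gamma_f) = l$ and
$$ a(\gamma_f) \le \sum_i l_i (\deg f_i - k) \le b .$$
The term of $\cA_s$ containing $H^\delta$ is at most $\max|H|$ in
absolute value. By \eqref{tall},
$$ a(\psi(\gamma_f)) \le \cA_1(\gamma_f) + \max|H|
   \le b - \chi(l) + 2\max|H| < 0 .$$
So the Fourier coefficients of $\psi(\gamma_f)$ of index $-1,\ldots,-k$
do not all vanish. They define the required map.
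\end{proof}

\section{Euler classes} \label{euler}

In this section we turn Theorem \ref{mapthm} into a relation between
power series. The difficulty is that $k$ is not controlled, so we need
to describe the cohomology of $Y_c/G$ with an error independent of $c$.

\subsection{Even periodic cohomology theories}

Let $E^*$ be a multiplicative cohomology theory on finite complexes
which is $2$-periodic, has $E^1(\mathrm{pt}) = 0$, and has Noetherian
coefficient ring $R = E^0(\mathrm{pt})$. We regard it as $\Z_2$-graded
and fix a complex orientation. We use the following standard facts
\cite[Part II]{ad}.
\begin{enumerate}
\item A complex line bundle $\cL$ has an Euler class $e(\cL) \in E^0$,
and its circle bundle has a natural Gysin sequence.
\item There is a formal group law $F_R$ over $R$ with $e(\cL \otimes
\cL') = F_R(e(\cL),e(\cL'))$.
\item If a sum of line bundles has a nowhere vanishing section, then the
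product of their Euler classes is zero.
\item The cohomology of a product of projective spaces is generated over
$R$ by the Euler classes of the hyperplane bundles.
\end{enumerate}
Ordinary integral cohomology, made periodic, is an example with $F_R = x
+ y$. It suffices for all our applications except Proposition
\ref{heights}.

\subsection{Weighted power series}

Let $S = R[[x_1,\ldots,x_N]]$, and give the monomial $x^d$ the {\em
weight} $l \cdot d$. There are finitely many monomials below any given
weight. For $y \neq 0$ let $w(y)$ be the least weight occurring in $y$,
and let $\init(y) \in R[x]$ be the sum of the terms of that weight. Let
$I_c \subset S$ be the ideal generated by the monomials of weight
greater than $c$. Its non-zero elements are the $y$ with $w(y) > c$. The
following is the Artin-Rees lemma for real weights.

\begin{lemma} \label{ar}
For any ideal $\fa \subset S$ there is $D \ge 0$ such that $\fa \cap I_c
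\subset I_{c-D} \, \fa$ for all $c \in \R$.
\end{lemma}

\begin{proof}
Since $R[x]$ is Noetherian, the ideal generated by all $\init(y)$, $y
\in \fa$, is generated by $\init(y_1),\ldots,\init(y_r)$ for some $y_j
\in \fa$. Let $D = \max w(y_j)$. Given $0 \neq y \in \fa$, write
$\init(y) = \sum b_j \init(y_j)$ with $b_j$ homogeneous of weight $w(y)
- w(y_j)$. Then $y - \sum b_j y_j$ lies in $\fa$, and is zero or has
larger weight than $y$. Repeat this step. The weights tend to infinity,
so in the limit $y = \sum b_j' y_j$ where all terms of the $b_j'$ have
weight at least $w(y) - D$.
\end{proof}

Identify $\ft_\Z^\vee$ with the group of characters of $U(1)^N$ trivial
on $G$, by $m \mapsto (\lan m,v_i \ran)_i \in \Z^N$. It is a direct
summand because $G$ is connected. Choose a basis $m_1,\ldots,m_N$ of
$\Z^N$ whose first $n$ elements are a basis of $\ft_\Z^\vee$, and put
$$ g_j = [m_{j1}]x_1 +_{F_R} \cdots +_{F_R} [m_{jN}] x_N \in S, \qquad
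   \fa_j = (g_1,\ldots,g_j) .$$
The linear terms of the $g_j$ form an invertible matrix, so $S =
R[[g_1,\ldots,g_N]]$. In particular $g_j$ is not a zero divisor modulo
$\fa_{j-1}$.

\begin{corollary} \label{divide}
For each $j$ there is $D \ge 0$ such that, for all $c$, if $g_j y \in
I_c + \fa_{j-1}$ then $y \in I_{c-D} + \fa_{j-1}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{ar} to $\fa_j$. Modulo $\fa_{j-1}$, the element $g_j y$
is congruent to an element of $\fa_j \cap I_c \subset I_{c-D} \, \fa_j$.
So it is congruent to $g_j y'$ for some $y' \in I_{c-D}$. Now cancel
$g_j$.
\end{proof}

\subsection{Cohomology of the quotients}

Let $G_j \subset U(1)^N$ be the common kernel of the characters
$m_1,\ldots,m_j$, so that $G_0 = U(1)^N$ and $G_n = G$. Let $\cL_i \to
Y_c/G_0$ be the line bundle associated to the $i$-th coordinate
character.

\begin{lemma} \label{base}
Sending $x_i$ to $e(\cL_i)$ gives an isomorphism $S/I_c \to
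E^*(Y_c/G_0)$.
\end{lemma}

\begin{proof}
The space $Y_c/G_0$ is a subcomplex of a product of projective spaces,
with one even-dimensional cell for each $d \in \Z_{\ge 0}^N$ such that
$l \cdot d \le c$. The remaining cells of the product are also even. So
$E^*(Y_c/G_0)$ is a free $R$-module of the same finite rank as $S/I_c$,
and it is generated as an algebra by the $e(\cL_i)$.

The coefficients $f_{ij}$ with $j < d_i$ form a section of $\bigoplus_i
\cL_i^{\oplus d_i}$. At a zero of this section $\deg f_i \ge d_i$ for
all $i$. So there is no zero if $l \cdot d > c$, and $x^d$ maps to zero
in that case. We obtain a surjection between free modules of equal
finite rank, which is an isomorphism.
\end{proof}

Composing with pull-back gives ring homomorphisms $\rho_c: S \to
E^*(Y_c/G_j)$, compatible with restriction to smaller $c$. The map
$Y_c/G_j \to Y_c/G_{j-1}$ is the circle bundle associated to $m_j$,
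whose Euler class is the image of $g_j$. Hence $\rho_c$ vanishes on $I_c
+ \fa_j$. The converse holds up to a bounded shift.

\begin{proposition} \label{shift}
For $j = 0,\ldots,n$ there is $C_j \ge 0$ such that for all $c \in \R$,
\begin{enumerate}
\item[(a)] the kernel of $\rho_c: S \to E^*(Y_c/G_j)$ is contained in
$I_{c - C_j} + \fa_j$;
\item[(b)] the restriction to $Y_{c-C_j}/G_j$ of any class in
$E^*(Y_c/G_j)$ lies in the image of $\rho_{c - C_j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $j = 0$ this is Lemma \ref{base}. Assume it for $j - 1$ with
constant $C$, and let $D$ be given by Corollary \ref{divide}. Write $P_c
= E^*(Y_c/G_{j-1})$ and $Q_c = E^*(Y_c/G_j)$, and consider the Gysin
sequence
$$ P_c \xrightarrow{\ g_j\ } P_c \xrightarrow{\ p^*\ } Q_c
   \xrightarrow{\ p_*\ } P_c \xrightarrow{\ g_j\ } P_c .$$
In the rest of the proof $\rho_c$ denotes the map to $P_c$.

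(a) If $p^* \rho_c(y) = 0$ then $\rho_c(y) = g_j \alpha$ for some
$\alpha \in P_c$. By (b) for $j-1$, the restriction of $\alpha$ to level
$c - C$ is $\rho_{c-C}(y')$ for some $y' \in S$. Then $y - g_j y'$ lies
in the kernel of $\rho_{c-C}$, hence in $I_{c-2C} + \fa_{j-1}$. So $y
\in I_{c-2C} + \fa_j$.

(b) Let $\beta \in Q_c$ and $\alpha = p_* \beta$, so that $g_j \alpha =
0$. At level $c - C$ we have $\alpha = \rho_{c-C}(y)$ for some $y$, and
$g_j y \in I_{c-2C} + \fa_{j-1}$ by (a) for $j-1$. Corollary
\ref{divide} gives $y \in I_{c-2C-D} + \fa_{j-1}$. So $\alpha$ vanishes
at level $c - 2C - D$, and at that level $\beta = p^* \alpha'$ for some
$\alpha'$. At level $c - 3C - D$ the class $\alpha'$ comes from $S$.

Thus we may take $C_j = 3C + D$.
\end{proof}

\begin{corollary} \label{relation}
If $\ti{L}$ is $G$-displaceable, then for some $k \ge 1$
$$ (x_1 \cdots x_N)^k \in I_{k|l|} + \fa_n .$$
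\end{corollary}

\begin{proof}
Apply Theorem \ref{mapthm} with $b = C_n$, and let $c = k|l| + C_n$. The
equivariant map is a nowhere vanishing section of the pull-back of
$(\cL_1 \oplus \cdots \oplus \cL_N)^{\oplus k}$ to $Y_c/G$. So
$\rho_c((x_1 \cdots x_N)^k) = 0$ in $E^*(Y_c/G)$, and Proposition
\ref{shift} (a) applies.
\end{proof}

\section{Non-displaceability via formal groups} \label{proofmain}

In this section we prove Theorem \ref{main}. We first show that any
formal group law is approximated by one coming from a cohomology theory
of the kind used above.

Given a formal group law over a ring $R$ and a prime $p$, let $u_j$ be
the coefficient of $x^{p^j}$ in $[p]x$, so that $u_0 = p$. We use two
classical results.

The first is Landweber's exact functor theorem \cite{la}. Suppose that
for every $p$ and $j$, multiplication by $u_j$ is injective on
$R/(u_0,\ldots,u_{j-1})$. Then $MU^*(\cdot) \otimes_{MU^*} R[\beta^{\pm
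1}]$, with $\beta$ of degree two, is a multiplicative cohomology theory
on finite complexes, complex oriented with the given law.

The second is Lazard's theorem \cite[Appendix A2]{rav}. The ring
carrying the universal law is polynomial over $\Z$ on generators $a_j$
of degree $j \ge 1$, where the coefficient of $x^i y^j$ has degree $i +
j - 1$. Modulo decomposables $u_j = \pm(p^{p^j - 1} - 1)a_{p^j - 1}$ for
$j \ge 1$. So over $\Z_{(p)}$ we may choose the generators with
$a_{p^j-1} = u_j$.

\begin{lemma} \label{approx}
Let $F$ be a formal group law over the valuation ring $\cO$ of a valued
field, and let $r_0$ be an integer. There are a theory $E$ as in Section
\ref{euler} and a ring homomorphism $R \to \cO$ such that the image $F'$
of $F_R$ agrees with $F$ in all terms of total degree less than $r_0$.
\end{lemma}

\begin{proof}
Suppose that $\cO/\m$ has characteristic $p > 0$. Then $F$ is classified
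by a homomorphism $\Z_{(p)}[a_1,a_2,\ldots] \to \cO$. Choose a power $r
= p^h \ge \max(r_0,3)$. Let $R = \Z_{(p)}[a_1,\ldots,a_{r-2}]$, mapping
to $\cO$ by restriction. Let $F_R$ be obtained from the universal law by
setting $a_{r-1} = 1$ and $a_j = 0$ for $j \ge r$. Then
$u_1,\ldots,u_{h-1}$ are distinct polynomial generators of $R$, $u_h =
1$, and the primes other than $p$ are invertible. So Landweber's
condition holds. The ring $R$ is Noetherian, and the terms of degree
less than $r$ involve only $a_1,\ldots,a_{r-2}$.

If $\cO/\m$ has characteristic zero then $\cO$ contains $\Q$. We argue
in the same way with $\Q$ in place of $\Z_{(p)}$ and any $r \ge
\max(r_0,3)$. Landweber's condition is then automatic.
\end{proof}

The next statement makes no assumption on the quotient, so it also
covers the singular quotients used in \cite{ww}.

\begin{theorem} \label{upstairs}
Let $G \subset U(1)^N$ be a subtorus and $l \in \R_{>0}^N$. If
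\eqref{balance} has a solution with $\nu(x_i) = l_i$ for some $K$ and
$F$, then $\mu^{-1}(l)$ is not $G$-displaceable.
\end{theorem}

\begin{proof}
Choose $r_0$ with $r_0 \min l_i > \max l_i$, and take $E$ and $F'$ from
Lemma \ref{approx}. We first replace the given solution $\xi \in \m^N$
by a solution for $F'$.

The surjection $\Z^N \to \ft_\Z$ splits, so there is an integer matrix
$\Pi$ which projects $\Z^N$ onto its kernel. For any abelian group $A$,
the solutions in $A^N$ of $\sum_i \lan m,v_i \ran x_i = 0$, $m \in
\ft_\Z^\vee$, are the image of $\Pi$, and $\Pi$ fixes them. Write
$\Pi_F$ and $\Pi_{F'}$ for the action of $\Pi$ on $\m^N$ with respect to
the two group laws. These maps are given by power series over $\cO$
which agree in degrees less than $r_0$. So $\xi' = \Pi_{F'}(\xi)$ solves
\eqref{balance} for $F'$, and since $\xi = \Pi_F(\xi)$,
$$ \nu(\xi_i' - \xi_i) \ge r_0 \min_j l_j > l_i .$$
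Hence $\nu(\xi_i') = l_i$.

As $K$ is complete, $R \to \cO$ extends to a homomorphism $S \to \cO$
with $x_i \mapsto \xi_i'$. It vanishes on $\fa_n$, and it maps
$I_{k|l|}$ to elements of valuation greater than $k|l|$. But it maps
$(x_1 \cdots x_N)^k$ to an element of valuation exactly $k|l|$. So the
relation in Corollary \ref{relation} holds for no $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A Hamiltonian displacing $L_\lambda$ is an invariant function on the
level set of the moment map of $G$. Extend it invariantly to $X$. The
resulting flow preserves the level set and covers the given flow, so it
displaces $\ti{L} = \mu^{-1}(l(\lambda))$. Multiply the Hamiltonian by
an invariant cutoff function equal to one near the compact set swept out
by $\ti{L}$. This shows that $\ti{L}$ is $G$-displaceable, contrary to
Theorem \ref{upstairs}.

Next suppose that $L_\lambda \times (S^1)^r$ is displaceable in $X \qu G
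\times T^*(S^1)^r$, with $S^1 = \R/\Z$. After a cutoff, the Hamiltonian
is supported where all cotangent coordinates are less than some
$\varrho$ in absolute value. We may enlarge $\varrho$ so that $\varrho =
\nu(y)$ for a power $y$ of $x_1$. The annulus $S^1 \times
(-\varrho,\varrho)$ embeds in the sphere $\C^2 \qu U(1)$ of area
$2\varrho$, with the zero section mapping to the equator. The equator is
$F$-balanced, by the solution $(y,y)$. So the product of $L_\lambda$
with $r$ equators is an $F$-balanced fiber of $X \qu G \times (\P^1)^r$
and is displaceable, contrary to the first part.
\end{proof}

\section{The additive group over $p$-adic fields}

In this section we take $F = x + y$ and prove Theorem \ref{six}. We fix
$\lambda$ and, when no confusion results, write $l_i$ for
$l_i(\lambda)$. For a set $A$ of indices let $\Gamma_A \subset \ft_\Z$
be the subgroup generated by the $v_j$ with $j \in A$.

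\subsection{A linear criterion}

Call a valued field {\em large} if its value group is $\R$ and its
residue field is infinite. The field $\Lambda$ is large. For each prime
$p$ and each $\tau \in (0,\infty)$ there is a large field with $\nu(p) =
\tau$: complete $\Q(t_s : s \in \R)$ for the Gauss valuation with
$\nu(p) = \tau$ and $\nu(t_s) = s$. The following lemma is a familiar
fact about tropical linear spaces; compare \cite{kl}.

\begin{lemma} \label{linear}
Let $K$ be large and choose $q_i \in K$ with $\nu(q_i) = l_i$. Then
$\lambda$ is balanced for the additive law over $K$ if for every $i$
\begin{equation} \label{member}
 q_i v_i \in M_i := \sum_{j \neq i} \cO \, q_j v_j \subset K \otimes
 \ft_\Z .
\end{equation}
\end{lemma}

\begin{proof}
The $i$-th condition gives a solution $x^{(i)}$ of $\sum x_j v_j = 0$
with $\nu(x^{(i)}_j) \ge l_j$ for all $j$, and with equality for $j =
i$. Consider $\sum b_i x^{(i)}$ with $b_i \in \cO$. Its $j$-th
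coordinate has valuation $l_j$ unless the residue of $(b_1,\ldots,b_N)$
lies on a certain hyperplane. The residue field is infinite, so these
$N$ hyperplanes can be avoided.
\end{proof}

\begin{proposition} \label{index}
Let $t > 0$ and $B = \{ i : l_i \le t \}$. Suppose that $\Gamma_B$ has
finite index $d > 1$ in $\ft_\Z$, and that each $i \in B$ satisfies one
of the following:
\begin{enumerate}
\item[(a)] $v_i$ is an integer combination of the $v_j$ with $j \neq i$
and $l_j \le l_i$;
\item[(b)] $l_i = t$, and $\Gamma_{B \setminus \{i\}}$ is a direct
summand of $\ft_\Z$ of rank $n - 1$.
\end{enumerate}
Then $\lambda$ is balanced for the additive law over some valued field.
\end{proposition}

\begin{proof}
Choose a prime $p$ dividing $d$. For $j \notin B$ let $p^{e_j}$ be the
$p$-part of the order of $v_j$ in $\ft_\Z/\Gamma_B$. The $v_j$ generate
$\ft_\Z$, so some $e_j$ is positive. Put
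$$ \tau = \min \{ (l_j - t)/e_j \ : \ j \notin B, \ e_j > 0 \} > 0 ,$$
and let $k$ be an index attaining the minimum. Let $K$ be large with
$\nu(p) = \tau$, and choose $q \in K$ with $\nu(q) = t$. We verify
\eqref{member}.

If $i \notin B$, then $M_i$ contains $q \cO \otimes \Gamma_B$, and so
contains $q p^{e_i} v_i$. This suffices, since $l_i \ge t + \tau e_i$.
In case (a) the condition is clear.

In case (b) let $m: \ft_\Z \to \Z$ be the surjection with kernel
$\Gamma_{B \setminus \{i\}}$ and $\lan m,v_i \ran = d$. It identifies
$\ft_\Z/\Gamma_B$ with $\Z/d$. Since $e_k > 0$ we have $\ord_p \lan m,
v_k \ran = \ord_p d - e_k$. Therefore
$$ \nu(q_k \lan m,v_k \ran) = l_k - \tau e_k + \nu(d) = t + \nu(d)
   = \nu(q_i \lan m,v_i \ran) .$$
So there is a unit $b \in \cO$ such that $m$ annihilates $q_i v_i - b
q_k v_k$. This vector lies in $q\cO \otimes \ft_\Z$, hence in $q \cO
\otimes \Gamma_{B \setminus \{i\}} \subset M_i$. As $q_k v_k \in M_i$,
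we get $q_i v_i \in M_i$.
\end{proof}

\begin{example} \label{blowups}
Take a compact toric manifold with $n \ge 3$, and coordinates in which
the polytope is $\{ \lambda_i \ge 0 \}$ near a vertex. Blow up twice by
imposing that
$$ l' = \lambda_1 + \cdots + \lambda_n - \eps, \qquad
   l'' = l' + \lambda_1 - \eps' $$
be non-negative, where $\eps$ is small and $\eps/(n-1) < \eps' < \eps$.
For $t$ in the non-empty interval
$$ (\eps - \eps')/(n-2) < t < (\eps + \eps')/n $$
consider the point with $\lambda_2 = \cdots = \lambda_n = l'' = t$. It
has $\lambda_1 = (\eps + \eps' - (n-2)t)/2 > t$ and $l' = (nt - \eps +
\eps')/2 > t$, and the other facets are far away. So the normals indexed
by $B$ are the standard basis vectors other than the first, together
with $(2,1,\ldots,1)$. They generate a subgroup of index two, and any $n
- 1$ of them extend to a basis. By Proposition \ref{index} and Theorem
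\ref{main} these fibers are non-displaceable. They are not
bulk-balanced, since the linear independence of these normals provides
an escape vector.
\end{example}

\subsection{Dimension at most six}

Now let $X \qu G$ be a compact toric manifold.

\begin{lemma} \label{saturated}
Suppose that $\{ j : l_j < t \} \subset A \subset \{ j : l_j \le t \}$
for some $t$, and that $\Gamma_A$ has rank at most two. Then $\Gamma_A$
is a direct summand of $\ft_\Z$.
\end{lemma}

\begin{proof}
Let $Q$ be the convex hull of $0$ and the $v_j$, $j \in A$. It is a
lattice polytope of dimension at most two, so it has a unimodular
triangulation. Hence its lattice points generate all lattice points in
its linear span, and it suffices to show that they lie in $\Gamma_A$.

Let $v = \sum_{j \in A} \theta_j v_j \neq 0$ be a lattice point, with
$\theta_j \ge 0$ and $\sum \theta_j \le 1$. The fan is smooth and
complete, so $v = \sum_{k \in \sigma} b_k v_k$ with positive integers
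$b_k$, where the facets indexed by $\sigma$ have a common point. The
affine function $\sum \theta_j l_j - \sum b_k l_k$ is a constant
$\kappa$, and evaluating at that point gives $\kappa \ge 0$. So
$$ \sum_{k \in \sigma} b_k l_k(\lambda) \le t - \kappa \le t .$$
If $l_k(\lambda) < t$ for all $k \in \sigma$, then $v \in \Gamma_A$.
Otherwise $v = v_k$ for a single $k$, and $\kappa = 0$. Then $\sum
\theta_j l_j$ vanishes on the $k$-th facet. This forces $\theta_j = 0$
for $j \neq k$, so $k \in A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
Suppose $m$ is an escape vector of multiplicity one with index $i$. For
any $F$, the elements of valuation greater than $l_i$ form a subgroup of
$\m$. Equation \eqref{balance} for $m$ puts $x_i$ in this subgroup, so
$\lambda$ is not $F$-balanced. This argument is valid in all dimensions.

Conversely, suppose there is no escape vector of multiplicity one. Let
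$A_i = \{ j \neq i : l_j \le l_i \}$, and call $i$ {\em free} if $v_i$
is not in the rational span of $\Gamma_{A_i}$. If no index is free, then
\eqref{member} holds over $\Lambda$ and we are done.

Let $i$ be free, $t = l_i$, and $B = A_i \cup \{i\}$. Then $\Gamma_B =
\Gamma_{A_i} \oplus \Z v_i$. If $\Gamma_B$ were a direct summand of
$\ft_\Z$, the projection to $\Z v_i$ would extend to an escape vector of
multiplicity one. So by Lemma \ref{saturated}, $n = 3$, $\Gamma_B$ has
finite index greater than one, and $\Gamma_{A_i}$ has rank two. This
applies to every free index. We check the hypothesis of Proposition
\ref{index} for each $j \in B$.

If $l_j < t$, then $A_j \cup \{j\} \subset A_i$ spans a space of
dimension at most two, so $j$ is not free. By Lemma \ref{saturated}
$\Gamma_{A_j}$ is a summand, so it contains $v_j$. This is case (a).

If $l_j = t$ and $j$ is free, then $\Gamma_{B \setminus \{j\}}$ has rank
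two and is a summand by Lemma \ref{saturated}. This is case (b).

If $l_j = t$ and $j$ is not free, then $v_j$ is a rational combination
of the other normals indexed by $B$. The vector $v_i$ does not occur in
it, because $i$ is free. By Lemma \ref{saturated} $\Gamma_{B \setminus
\{i,j\}}$ is a summand, so it contains $v_j$. This is case (a).

So $\lambda$ is balanced. The last claim follows from Theorem
\ref{main}.
\end{proof}

\section{Toric Fano threefolds}

In this section we prove Theorem \ref{fano}. Call a non-zero $m \in
\ft_\Z^\vee$ {\em short} if all $\lan m,v_j \ran$ lie in $\{0,\pm 1\}$.
If $m$ is short and the least of the $l_j$ with $\lan m,v_j \ran \neq 0$
occurs only once, then one of $\pm m$ satisfies \eqref{probe}.

The smooth toric Fano threefolds were classified by Batyrev \cite{ba}
and Watanabe-Watanabe \cite{wa}, see also \cite[Section 2.3]{oda}. There
are eighteen:
\begin{enumerate}
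\item[(A)] thirteen toric bundles over $\P^1$ with fiber a toric del
Pezzo surface;
\item[(B)] $\P^3$, its blow-up at a point, and its blow-up at a point
and a disjoint line;
\item[(C)] $\P(\cO \oplus \cO(2)) \to \P^2$, and its blow-up along a
line in the section with positive normal bundle.
\end{enumerate}

\begin{lemma} \label{roots}
In cases (A) and (B), any three linearly independent normals form a
basis of $\ft_\Z$.
\end{lemma}

\begin{proof}
This property holds for the roots $e_a - e_b$, $1 \le a \neq b \le 4$,
in the lattice they generate. So it suffices to realize the normals as
roots. The normals of a toric del Pezzo surface can be taken among the
six roots with $a,b \le 3$. A bundle over $\P^1$ has two more normals.
By the Fano condition their sum is zero or a normal of the fiber, so it
has the form $e_a - e_b$ with $a,b \le 3$, possibly equal. We may then
take them to be $e_a - e_4$ and $e_4 - e_b$. For $\P^3$ take $e_1 -
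e_2$, $e_2 - e_3$, $e_3 - e_4$, $e_4 - e_1$. The two blow-ups add $e_1 -
e_4$ and $e_4 - e_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
We have (iv) $\Rightarrow$ (i) by McDuff's lemma, (i) $\Rightarrow$ (ii)
trivially, and (ii) $\Rightarrow$ (iii) by Theorem \ref{six}. It remains
to deduce (iv) from (iii). Let $m$ be an escape vector of multiplicity
one with index $i$.

In cases (A) and (B), choose a maximal independent subset of $\{ v_j : j
\in A_i \}$, add $v_i$, and complete to a basis using further normals.
The dual basis vector belonging to $v_i$ is short, by Lemma \ref{roots}
and Cramer's rule. It annihilates $\Gamma_{A_i}$, so it is a probe.

In case (C) the normals are
$$ v_1 = (1,0,0), \quad v_2 = (0,1,0), \quad v_3 = (-1,-1,2), \quad
   v_4 = -v_5 = (0,0,1), $$
together with $v_6 = (-1,-1,1)$ for the blow-up. If there is no blow-up
we set $l_6 = \infty$. Suppose there is no probe. The short vector
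$(1,-1,0)$ shows that $l_1$ and $l_2$ have a common value $t$. The short
vectors $(-1,0,0)$ and $(1,0,1)$ show that the minimum occurs at least
twice in each of the lists
$$ \text{(I)} \ \ t, l_3, l_6, \qquad \qquad
   \text{(II)} \ \ t, l_3, l_4, l_5 .$$
Put $y_j = \lan m,v_j \ran$ and $r = \min(t,l_3)$. Among the indices $j$
with $l_j \le l_i$, only $i$ has $y_j \neq 0$. We also have
$$ y_1 + y_2 + y_3 = 2y_4, \qquad y_5 = -y_4, \qquad y_6 = y_3 - y_4 .$$

If $l_i < r$, then $i \in \{4,5\}$ by (I), and $l_4 = l_5$ by (II). This
is impossible since $y_4$ and $y_5$ are both non-zero. So $l_i \ge r$.

If $t = l_3$, then $y_1,y_2,y_3$ all vanish except possibly for one
which equals $1$. Their sum is even, so they all vanish. Then $m = 0$, a
contradiction.

If $t \neq l_3$, then $l_6 = r$ by (I) and $\min(l_4,l_5) \le r$ by
(II). Suppose $l_3 = r$. At most one of $y_3,y_4,y_6$ is non-zero, so
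all three vanish. Then $y_1 = -y_2 \neq 0$ and $i \in \{1,2\}$, contrary
to $l_1 = l_2$. Suppose instead $t = r$. At most one of
$y_1,y_2,y_4,y_6$ is non-zero, and $y_1 + y_2 + y_6 = y_4$. So all four
vanish and $m = 0$, again a contradiction.
\end{proof}

\section{Projective bundles and formal groups of higher height}

In this section we extend Example \ref{first} to higher dimensions, and
use it to show that every prime and every height is needed in Theorem
\ref{main}. Let $Z_{n,k}$ be the bundle $\P(\cO \oplus \cO(k)) \to
\P^{n-1}$, which is Fano for $0 \le k < n$. Its polytope has facets
indexed by $1,\ldots,n,+,-$, and is determined by the relations
$$ l_1 + \cdots + l_n = k l_+ + \eps, \qquad l_+ + l_- = \kappa $$
with parameters $\eps,\kappa > 0$. Equation \eqref{balance} becomes
\begin{equation} \label{bundleeq}
 x_1 = \cdots = x_n =: u, \qquad [k]u +_F x_+ = x_- .
\end{equation}

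\begin{proposition} \label{bundles}
Let $2 \le k \le n$. A fiber of $Z_{n,k}$ is non-displaceable if and
only if $l_1,\ldots,l_n$ have a common value $t$ and either $t \le
\min(l_+,l_-)$ or $l_+ = l_-$.
\end{proposition}

\begin{proof}
For the additive law over a large field, \eqref{bundleeq} has a solution
with the required valuations when the least of $t + \nu(k)$, $l_+$,
$l_-$ occurs twice. Since $k \ge 2$, the field can be chosen to make
$\nu(k)$ any non-negative number. So the condition is sufficient, by
Theorem \ref{main}.

Suppose the condition fails. If $l_i < l_j$ for some $i,j \le n$, the
vector pairing to $1$ with $v_i$, to $-1$ with $v_j$, and to zero with
the other normals is a probe. Otherwise $l_+ \neq l_-$ and the smaller
of the two is less than $t$. Take the short vector pairing to $1$ with
$v_1,\ldots,v_k,v_+$, to $-1$ with $v_-$, and to zero with the other
normals. Up to sign it is a probe.
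\end{proof}

Recall that a formal group law over a field of characteristic $p$ has
{\em height} $h$ if the first non-zero term of $[p]x$ has degree $p^h$.
The additive law has infinite height.

\begin{proposition} \label{heights}
For every prime $p$ and every $h \ge 1$, there is a Fano toric manifold
with a toric symplectic form and an interior point $\lambda$ such that
\begin{enumerate}
\item[(a)] $\lambda$ is $F$-balanced for some $F$, so $L_\lambda$ is
non-displaceable;
\item[(b)] whenever $\lambda$ is $F$-balanced, $\cO/\m$ has
characteristic $p$ and the reduction of $F$ has height $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r = p^h$. For $t = 1,\ldots,r+1$ take $Z_{pr+1,p}$ with $\eps = t$
and $\kappa = 3rt$, and the point with
$$ l_1 = \cdots = l_{pr+1} = t, \qquad l_+ = rt, \qquad l_- = 2rt .$$
Let $\lambda$ be the product of these $r+1$ points. By \eqref{bundleeq},
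it is $F$-balanced if and only if for each $t$ there is $u_t \in \m$
with
$$ \nu(u_t) = t, \qquad \nu([p]u_t) = rt .$$
(Given $u_t$, take $x_- = u_t^{2r}$ and solve for $x_+$.) The Honda law
over $\F_p$ has $[p]x = x^r$, see \cite[Appendix A2]{rav}. Taking $K =
\F_p((q))$ and $u_t = q^t$ proves (a).

For (b) write $[p]x = \sum_{j \ge 1} b_j x^j$. Let $\varphi(t) = \min_j
(\nu(b_j) + jt)$, and let $J(t)$ be the set of $j$ attaining the
minimum. For $t = 1,\ldots,r+1$ we have $\varphi(t) \le rt$, with
equality if $J(t)$ is a singleton. In particular $J(t) \subset
\{1,\ldots,r\}$. Also $\min J(t) \ge \max J(t')$ for $t < t'$. So $J(t)$
fails to be a singleton for at most $r - 1$ of these values.

Choose $t < t'$ for which it is a singleton, and let $J(t) = \{j\}$.
Then
$$ \nu(b_j) + jt = rt, \qquad \nu(b_j) + jt' \ge rt' .$$
Subtracting gives $j \ge r$. So $j = r$ and $\nu(b_r) = 0$. For $i < r$
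we get $\nu(b_i) > (r - i)t > 0$. Since $b_1 = p$, this proves (b).
\end{proof}

\section{Relationship to Floer cohomology}

We end with what is not proved here. The relation in Corollary
\ref{relation} is the one that we would expect from the vanishing of a
quasimap Floer theory with coefficients in $E$, with $x_i$ recording the
$i$-th basic disk. We have not constructed such a theory, and nothing
above depends on one. In particular, for the new fibers we do not obtain
the lower bound of $2^n$ transverse intersection points which
\cite{fooo2} and \cite{wo} prove for bulk-balanced fibers.

We also do not know whether the converse of Theorem \ref{main} holds for
compact toric manifolds beyond the cases in Theorem \ref{fano} and
Proposition \ref{bundles}. A point with a unique closest facet has an
escape vector of multiplicity one, so it is never $F$-balanced. Thus the
open sets of undecided fibers in toric surfaces found in \cite{abm}
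remain undecided. In dimension at most six, Theorem \ref{six} leaves the
following question: does an escape vector of multiplicity one always
make the fiber displaceable?

\end{document}
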